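# The favourite region conjecture for directed polymers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Comets and Nguyen proved that the endpoint of the stationary log-gamma polymer concentrates in one region of bounded size, and they identified its limit law. We prove that this localization holds in every dimension, for every i.i.d. environment with a small exponential moment, throughout the low temperature phase. The bound is uniform in the length of the polymer and holds at every time along the path. We also prove that their limit theorem holds for the log-gamma polymer without boundary conditions.

## 1. Results

Let $S$ be simple random walk on $\mathbb Z^d$, $d\ge1$, started at $0$, with expectation $E$. Let $\omega(k,x)$, $k\ge1$, $x\in\mathbb Z^d$, be i.i.d. under $\mathbb P$, with
$$\mathbb E e^{s|\omega|}<\infty\quad\text{for some } s\in(0,1].\tag{1}$$
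The inverse temperature is absorbed into $\omega$. Put
$$Z_n=E\exp\sum_{k=1}^n\omega(k,S_k),\qquad A_n=\mathbb E\log Z_n ,$$
and let $Z_n(x)$ be the contribution of $\{S_n=x\}$ to $Z_n$. Let $\mu_n$ be the corresponding polymer measure. Write $\rho_{n,k}(x)=\mu_n(S_k=x)$, and let $x_{n,k}$ be a mode of $\rho_{n,k}$. The norm $|\cdot|$ is the $\ell^1$ norm.

The sequence $A_n$ is superadditive and $O(n)$, so $p=\lim A_n/n=\sup A_n/n$ exists. The *low temperature phase* is defined by
$$p<\log\mathbb E e^{\omega},\tag{2}$$
where the right side may be infinite. For nonconstant $\omega$ with all exponential moments, (2) always holds in $d=1,2$ [CV, L].

The *favourite region conjecture* says that under (2) the endpoint concentrates in a single region of stochastically bounded diameter. See [BC1], [B3, §2.11] and [DZ1], where it is also stated for intermediate points.

### Previous results

- Comets and Nguyen [CN] treated the log-gamma polymer in $d=1$ with stationary boundary conditions. They proved that the endpoint distribution, seen from its mode, converges in law in total variation norm. They left the model without boundary conditions open.
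- Das and Zhu proved the analogous result for the continuum polymer in $d=1$, including intermediate points [DZ1]. They also treated the half-space log-gamma polymer pinned to its boundary [DZ2]. All these models are exactly solvable.
- For general environments, the largest atom of $\rho_{n,n}$ has positive Cesàro mean [CH, CSY]. Bates and Chatterjee [BC1] proved that $\rho_{n,n}$ is asymptotically purely atomic in the Cesàro sense. They also proved concentration in a bounded region along a set of times of *positive density*. Density one was conditional on an unproved "single-copy condition". These results were extended to other walks in [B1, BS].
- For Gaussian environments, the path has positive overlap with one of a bounded number of distinguished paths [BC2, B2].

### New results

**Theorem 1.** *Assume (1) and (2). Then, in every dimension,*
$$\lim_{K\to\infty}\ \sup_{0\le k\le n<\infty}\ \mathbb E\,\mu_n\big(|S_k-x_{n,k}|>K\big)=0 .$$
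*Equivalently, the random measures $\rho_{n,k}(x_{n,k}+\cdot)$, $0\le k\le n<\infty$, form a tight family in $\ell^1(\mathbb Z^d)$. Moreover, for every $a>0$ the random variables $\sum_x\rho_{n,k}(x)^a$ are tight.*

Condition (2) is sharp. If $\omega$ has all exponential moments and (2) fails, the Cesàro mean of $\max_x\rho_{n,n}(x)$ tends to zero [CSY].

**Corollary 2.** *Assume (1) and (2). Two independent samples $S,S'$ from $\mu_n$ satisfy $\inf_{k\le n}\mathbb E\,\mu_n^{\otimes2}(S_k=S'_k)>0$. Also, there are nearest-neighbour paths $\pi^n$, depending only on $\omega$, such that*
$$\lim_{K\to\infty}\ \sup_{n\ge1}\ \mathbb E\,\mu_n\Big[\tfrac1n\#\{k\le n:|S_k-\pi^n_k|>K\}\Big]=0 .$$

For the log-gamma model we identify the limit. Fix $\theta>0$. Consider the random walk with steps $\log(G/G')$, where $G,G'$ are independent Gamma$(\theta)$ variables. Let $(R_k)_{k\ge0}$ and $(R_{-k})_{k\ge0}$ be two independent copies of this walk, started at $0$ and conditioned to stay positive.

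**Theorem 3.** *Let $d=1$ and $e^{-\omega}\sim\mathrm{Gamma}(2\theta)$, with no boundary conditions. For every $\theta>0$,*
$$\big(\rho_{n,n}(x_{n,n}+2k)\big)_{k\in\mathbb Z}\ \longrightarrow\ \xi=\Big(e^{-R_k}\Big/\sum_{j\in\mathbb Z}e^{-R_j}\Big)_{k\in\mathbb Z}$$
*in law in $\ell^1(\mathbb Z)$.*

This $\xi$ is the equilibrium limit of [CN, Theorem 1]. For general environments we prove tightness, and do not claim that the limit law is unique.

### Plan of the proof

Section 2 shows that adding $\ell$ steps to a polymer of any length adds at most $p\ell+o(\ell)$ to its mean free energy. Section 3 shows that an excess free energy $h$ can be gained with probability $e^{-o(h)}$. Section 4 inserts an independent slab of environment at time $k$ and deduces that $\rho_{n,k}$ has only $e^{o(h)}$ atoms larger than $e^{-h}$.

In Section 5, this count implies that resampling some earlier time slice barely changes $\rho_{n,k}$. Two distant favourite regions would respond differently to that resampling, so there is only one. Section 6 proves Theorem 3.

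In Sections 2–5 we subtract $p$ from $\omega$. Thus
$$p=0,\qquad -Cn\le A_n\le0,\qquad \mathbb Ee^\omega>1 .$$
In particular $\omega$ is nonconstant. Constants $C$ depend only on $d$ and the law of $\omega$, unless indicated. *Slice $t$* means $\omega(t,\cdot)$, and $\mathcal F_t$ is generated by the slices up to $t$.

## 2. Increments of the mean free energy

This section does not use (2). Let $\mathcal R_n=\{z\in\mathbb Z^d:|z|\le n,\ |z|\equiv n \bmod 2\}$, and let $\gamma_n(z)=\mathbb E\log Z_n(z)$ for $z\in\mathcal R_n$. Then $-Cn\le\gamma_n(z)\le0$ and $\gamma_{n+m}(z+z')\ge\gamma_n(z)+\gamma_m(z')$.

The first two lemmas are standard in spirit; compare [Ke].

**Lemma 4.** *Let $X$ be $\log Z_n$ or $\log Z_n(z)$, with $n\ge1$ and $z\in\mathcal R_n$. With $\lambda_n=C\sqrt n\log(n+1)\ge1$, we have $\mathbb E\exp(\pm(X-\mathbb EX)/\lambda_n)\le e^4$.*

*Proof.* Put $M_j=\max_{|x|\le n}|\omega(j,x)|$. The martingale increments $D_j$ of $X$ satisfy $|D_j|\le M_j+\mathbb EM_j$. Since $\mathbb Ee^{sM_j}\le C(2n+1)^d$, Jensen's inequality gives $\mathbb E[e^{|D_j|/L}\mid\mathcal F_{j-1}]\le4$ for $L=C\log(n+1)$. Hence $\mathbb E[e^{uD_j/L}\mid\mathcal F_{j-1}]\le1+4u^2$ for $|u|\le1$. Take $u=\pm n^{-1/2}$. ∎

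**Lemma 5.** *There is a continuous, even, concave function $g$ on $B=\{v\in\mathbb R^d:|v|\le1\}$, with $g\le0=g(0)$, such that*
$$|\gamma_n(z)-ng(z/n)|\le Cn^{3/4}\qquad(z\in\mathcal R_n).$$
*In particular $A_n\ge-Cn^{3/4}$.*

*Proof.* Let $g_m$ be the least concave majorant on $B$ of the function $z/m\mapsto\gamma_m(z)/m$. It is continuous, even and nonpositive.

Split $Z_{Jm}(z)$ according to the positions at times $m,2m,\dots$. There are at most $(2m+1)^{dJ}$ terms, each a product of $J$ independent factors. Lemma 4 and the inequality $\log\sum e^{X_i}\le\lambda_m\log\sum e^{X_i/\lambda_m}$ give
$$\gamma_{Jm}(z)\le Jm\,\big[g_m(z/Jm)+\delta_m\big],\qquad\delta_m=Cm^{-1/2}\log^2(m+1).$$
Since $m\gamma_n(z)\le\gamma_{mn}(mz)$, we get $g_n\le g_m+\delta_m$ for all $m,n$. So $g_m$ converges uniformly to a function $g$ with $g_m\le g\le g_m+\delta_m$. In particular $\gamma_n(z)\le ng(z/n)$.

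For the reverse bound, Carathéodory's theorem gives at most $d+2$ numbers $c_i\ge0$ and points $z_i\in\mathcal R_m$ with
$$\sum c_i(m,z_i)=(n,z),\qquad\sum c_i\gamma_m(z_i)=ng_m(z/n).$$
The remainder $(n',z')=(n,z)-\sum\lfloor c_i\rfloor(m,z_i)$ satisfies $z'\in\mathcal R_{n'}$ and $n'\le(d+2)m$. Superadditivity and $\gamma_m\le0$ give $\gamma_n(z)\ge ng_m(z/n)-Cm$. Take $m=\lceil n^{2/3}\rceil$.

Finally, Lemma 4 gives $A_n/n\le\max g+\delta_n$. Hence $g(0)=\max g=0$. ∎

The next bound is uniform in $n$. This is what removes the need for Cesàro averages.

**Proposition 6.** *For all $n\ge0$ and $\ell\ge1$, $\ A_{n+\ell}-A_n\le C\ell^{15/16}$.*

*Proof.* **Step 1: a variational approximation.** Put $c=2d$ and $\Lambda=\{y\in\mathbb Z^d:|y|\text{ even}\}$. The set $Q=[0,2)\times[0,1)^{d-1}$ is a fundamental domain of $\Lambda$, and $|x|\le c$ on $Q$.

Fix $m\ge0$. Let $H(y)$ be the logarithm of the length-$m$ partition function started at $y$. This is a stationary field. For real $t\ge c$ and $x\in\mathbb R^d$, define
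$$u_t(x)=\max_{y\in\Lambda,\ |x-y|\le t}\Big[H(y)+tg\Big(\frac{x-y}t\Big)\Big],\qquad U(t)=\frac12\int_Q\mathbb Eu_t(x)\,dx .$$
For even $t$, split $Z_{m+t}$ at time $t$. Lemmas 4 and 5 give $|\mathbb Eu_t(0)-A_{m+t}|\le Ct^{3/4}$. By concavity of $g$, we have $u_{t+c}(x')\ge u_t(x)-C$ whenever $|x-x'|\le c$. Therefore, for even $t\ge2c$,
$$A_{m+t-c}-Ct^{3/4}\le U(t)\le A_{m+t+c}+Ct^{3/4}.\tag{3}$$

**Step 2: a volume inequality.** We claim that for $c\le a<b$ and $r\ge1$,
$$0\le U(rb)-U(ra)\le r^{d+1}\big(U(b)-U(a)\big).\tag{4}$$
This is a version of Kneser's inequality for parallel sets [Kn].

The set $\mathcal K=\{(v,h):v\in B,\ h\le g(v)\}\subset\mathbb R^{d+1}$ is closed, convex and contains $0$. Its gauge $\mathsf N(w)=\inf\{t>0:w\in t\mathcal K\}\in[0,\infty]$ is subadditive and positively homogeneous. Put
$$P_y=(y,H(y)),\qquad T(w)=\min_{y\in\Lambda}\mathsf N(w-P_y).$$
Then $T(x,h)\le t$ if and only if $h\le u_t(x)$. If $T(w)<\infty$, there are finitely many minimizers. Assign $w$ to the lexicographically first one, and call the resulting cells $V_y$.

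Let $w\in V_y$ and $w'=P_y+\alpha(w-P_y)$ with $0<\alpha\le1$. Then $\mathsf N(w'-P_y)=\alpha T(w)$, while for every $y'$,
$$\mathsf N(w'-P_{y'})\ge\mathsf N(w-P_{y'})-(1-\alpha)T(w)\ge\alpha T(w).$$
The last inequality is strict if $y'$ precedes $y$. Thus $w'\in V_y$ and $T(w')=\alpha T(w)$.

By stationarity,
$$U(b)-U(a)=\tfrac12\,\mathbb E\operatorname{vol}\big(V_0\cap\{a<T\le b\}\big).$$
The contraction about $P_0$ with ratio $1/r$ maps $V_0\cap\{ra<T\le rb\}$ into $V_0\cap\{a<T\le b\}$. This proves (4).

Now let $t\ge2c$, $0<\ell'\le t/4$ and $q=1+\ell'/t$. Apply (4) with $[a,b]=[tq^{-j},tq^{1-j}]$ and $r=q^j$, and sum over $1\le j\le\log2/\log q$. We obtain
$$U(t+\ell')-U(t)\le C\,\frac{\ell'}t\,\big(U(t)-U(t/2)\big).\tag{5}$$

**Step 3: iteration.** Fix $n_*$ and put $D(\ell)=\max_{n\le n_*}(A_{n+\ell}-A_n)^+$. This is bounded in $\ell$, because $A_{n+\ell}\le0$. Let $\ell\ge\ell_0$ be even, with $\ell_0$ a large constant, and let $t=4\lceil\ell^{5/4}\rceil$.

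If $n<t+c$, then $A_{n+\ell}-A_n\le-A_n\le Ct^{3/4}$. Otherwise use (3) and (5) with $m=n-t-c$ and $\ell'=\ell+2c$. The two cases give
$$D(\ell)\le C\,\frac\ell t\,D(t/2+2c)+C\ell^{15/16}.$$
So the finite number $D^*=\sup\{\ell^{-15/16}D(\ell):\ell\ge\ell_0\text{ even}\}$ satisfies $D^*\le C\ell_0^{-1/64}D^*+C$. For large $\ell_0$, this bounds $D^*$ independently of $n_*$.

The remaining values of $\ell$ follow from $A_{n+\ell}\le A_{n+\ell'}+C(\ell'-\ell)$ for $\ell'\ge\ell$. ∎

## 3. Large gains have subexponential cost

**Proposition 7.** *For every $b>0$ there are an even $m$ and $h_1>0$ such that*
$$\mathbb P\big(Z_{jm}(0)\ge e^{jh_1}\big)\ge e^{-bjh_1}\qquad\text{for all }j\ge1.$$

The proof uses the fractional moment criterion of [CV]. The idea of counting independent opportunities for a large gain comes from Junk's lower bound on the tail exponent in weak disorder [J].

*Proof.* Define
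$$\kappa=\inf\big\{-h^{-1}\log\mathbb P(Z_n(x)\ge e^h):\ n\ge1,\ x\in\mathbb Z^d,\ h>0\big\}.$$
It suffices to show $\kappa=0$. Indeed, we can then concatenate independent blocks going from $0$ to $x$ and back, using reflection symmetry. Suppose that $\kappa>0$. We first record three facts.

**(a) $\kappa<1$.** Otherwise $\mathbb EZ_n(x)^a\le C_a$ for every $a\in(0,1)$, so $\mathbb EZ_n^a$ grows at most polynomially. But Jensen's inequality gives $\mathbb EZ_n^a\ge(\mathbb Ee^{a\omega})^n$, and $\mathbb Ee^{a\omega}>1$ for $a$ close to $1$.

**(b) For $h>0$, $\ \mathbb P(Z_n(x)\ge e^h\text{ for some }n,x)\le e^{-\kappa h}$.** Let $q$ be the probability that this happens by time $N$. Restart the polymer at the first such point $(n,x)$, and repeat $j$ times. A union bound gives $q^j\le jN(2jN+1)^de^{-\kappa jh}$. Let $j\to\infty$, then $N\to\infty$.

Now put $D=2(d+1)/\kappa$, and fix $0<\varepsilon<\kappa/2$ with $15\varepsilon D<1$. Set
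$$a=\kappa-\varepsilon,\qquad M_n=\sum_xZ_n(x)^a .$$
Note that $a<1$ and $aD\ge d+1$.

**(c) $\mathbb EM_\tau\ge1$ for every stopping time $\tau$ with $1\le\tau\le N$.** The numbers $\phi(n)=\mathbb EZ_n^a$ are finite because $a<\kappa$. Splitting at time $\tau$ gives, for $n\ge N$,
$$\phi(n)\le\mathbb EM_\tau\cdot\max_{n-N\le j<n}\phi(j).$$
If $\mathbb EM_\tau<1$, then $\phi$ decays exponentially. Since $aA_n\le\log\phi(n)$, this contradicts $p=0$.

**A lower bound for reaching a high level.** Let $N$ be large and $\ell=\lceil\log^2N\rceil$. We claim that for $n\le N$, $h>0$ and $D'\in\{D,5D\}$,
$$\mathbb P\Big(\max_{n\le j\le n+\ell}\max_yZ_j(y)\ge e^h\,\Big|\,\mathcal F_n\Big)\ge N^{-3\varepsilon D'}\min\big\{1,\ e^{-ah}M_n-(2N+1)^dN^{-aD'}\big\}.\tag{6}$$

Put $w_x=e^{-h}Z_n(x)$. We may assume that all $w_x<1$. For $x$ with $w_x\ge N^{-D'}$, let $E_x$ be the event that some point-to-point partition function started at $(n,x)$ reaches $1/w_x$ within $\ell$ steps.

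Fix one triple in the definition of $\kappa$ whose value is below $\kappa+\varepsilon$. Concatenating $O(\log N)$ copies of it gives
$$\mathbb P(E_x\mid\mathcal F_n)\ge c_\varepsilon w_x^{\kappa+\varepsilon}\ge c_\varepsilon N^{-2\varepsilon D'}w_x^a .$$
The events $E_x$ with $x$ in one coset of $(2\ell+1)\mathbb Z^d$ are conditionally independent. Choose the coset with the largest sum of probabilities. A union of independent events with probabilities $q_i$ has probability at least $\frac12\min\{1,\sum q_i\}$. The omitted sites contribute at most $(2N+1)^dN^{-aD'}$ to $\sum w_x^a$. This proves (6), since $N^{\varepsilon D'}$ absorbs constants and powers of $\ell$.

**The contradiction.** Let $M^*=\max_{n\le N}M_n$. Apply (6) with $D'=D$ at the first time that $M_n\ge e^{ah}$, and compare with (b). This gives
$$\mathbb P(M^*\ge e^{ah})\le2N^{3\varepsilon D}e^{-\kappa h}\qquad(h>0).$$
With $h_0=4D\log N$, integration gives, for large $N$,
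$$\mathbb E[M^*;M^*\ge e^{ah_0}]\le2(\kappa/\varepsilon)N^{-\varepsilon D}\le\tfrac12 .$$
Let $\tau\ge1$ be the first time that $M_n\ge e^{ah_0}$. The last display, and (c) applied to $\tau\wedge n$, give
$$\mathbb P(\tau\le N)\le e^{-ah_0},\qquad\mathbb E[M_n;\tau>n]\ge\tfrac12\quad(1\le n\le N).$$
Now use (6) with $D'=5D$ and $h=h_0$ on the event $\{\tau>n\}$. There $e^{-ah_0}M_n<1$. Also $(2N+1)^dN^{-5aD}\le\frac14e^{-ah_0}$. Hence
$$\mathbb P(n<\tau\le n+\ell)\ge\tfrac14N^{-15\varepsilon D}e^{-ah_0}.$$
The sum of the left side over $1\le n\le N-\ell$ is at most $\ell\,\mathbb P(\tau\le N)$. Thus $\ell\ge\frac14(N-\ell)N^{-15\varepsilon D}$, which is false for large $N$. ∎

## 4. Inserting a slab

**Proposition 8.** *For every $a>0$, the variables $\sum_x\rho_{n,k}(x)^a$, $0\le k\le n<\infty$, are tight.*

*Proof.* Write $\rho=\rho_{n,k}$. Insert $\ell$ independent slices between slices $k$ and $k+1$, with $\ell$ even. The new partition function $Z^+$ has the law of $Z_{n+\ell}$.

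Let $W_x$ be the partition function from $x$ to $x$ across the inserted slab. It has the law of $Z_\ell(0)$, and the field $W$ is independent of $\rho$. Keeping only paths that enter and leave the slab at the same site gives $Z^+\ge Z_n\sum_x\rho(x)W_x$. So, by Proposition 6, the variable $Y=\log\sum_x\rho(x)W_x$ satisfies
$$\mathbb EY\le A_{n+\ell}-A_n\le C\ell^{15/16}.$$
Jensen's inequality and Lemmas 4 and 5 give $\mathbb EY^-\le\mathbb E|\log Z_\ell(0)|\le C\ell^{3/4}$. Hence $\mathbb EY^+\le C\ell^{15/16}$.

Put $b=a/12$ and $\mathcal N(h)=\#\{x:\rho(x)\ge e^{-h}\}$. For large $h$, take $\ell=m\lceil2h/h_1\rceil$, with $m,h_1$ from Proposition 7. Then $\mathbb P(W_x\ge e^{2h})\ge c_ae^{-2bh}$.

Suppose $\mathcal N(h)\ge e^{3bh}$. At least $e^{3bh}(2\ell+1)^{-d}$ of the counted sites lie in one coset of $(2\ell+1)\mathbb Z^d$, and their variables $W_x$ are independent. So $Y\ge h$ with conditional probability at least $1/2$. It follows that, uniformly in $n$ and $k$,
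$$\mathbb P\big(\mathcal N(h)\ge e^{ah/4}\big)\le C_ah^{-1/16}.$$
Outside an event of probability $C_a2^{-i/16}$, we therefore have $\mathcal N(2^j)\le e^{a2^j/4}$ for all $j\ge i$. In that case
$$\sum_x\rho(x)^a\le e^{a2^i/4}+\sum_{j>i}e^{a2^j/4-a2^{j-1}},$$
which is a finite deterministic bound. ∎

We also need to know that the polymer sees weights of bounded size.

**Lemma 9.** $\displaystyle\lim_{M\to\infty}\ \sup_{1\le t\le n<\infty}\mathbb E\,\mu_n(|\omega(t,S_t)|>M)=0$.

*Proof.* Set slice $t$ to zero. Let $Z^0$ be the resulting partition function and $\nu$ the resulting law of $S_t$. Write $\omega_x=\omega(t,x)$; these variables are independent of $\nu$. Put $W=Z_n/Z^0=\sum\nu(x)e^{\omega_x}$.

Conditioning the walk on its $t$-th step writes $Z^0$ as an average of $2d$ variables, each with the law of $Z_{n-1}$. Hence $\mathbb E\log W\le A_n-A_{n-1}\le C$. Since $\log W\ge\sum\nu(x)\omega_x$, we get $\mathbb E|\log W|\le C$.

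Let $\zeta=\sum\nu(x)^s\omega_x/\sum\nu(x)^s$, so that $\mathbb E|\zeta|\le C$. By Jensen's inequality,
$$\sum_x\rho_{n,t}(x)^s\ge W^{-s}e^{s\zeta}\sum_x\nu(x)^s .$$
Proposition 8 now shows that $\sum\nu(x)^s$ is tight. Finally,
$$\mu_n(|\omega(t,S_t)|>M)=W^{-1}\sum_x\nu(x)e^{\omega_x}\mathbf 1_{|\omega_x|>M}.$$
Given $\nu$, the last sum has $s$-th moment at most $\mathbb E[e^{s\omega};|\omega|>M]\sum\nu(x)^s$. So the left side tends to zero in probability, uniformly in $n$ and $t$. It is bounded by $1$, and the lemma follows. ∎

## 5. Resampling a slice

Fix $M\ge1$ so large that the law $\pi_M$ of $\omega$ given $|\omega|\le M$ is nondegenerate. Call a site *active* if $|\omega|\le M$ there. Define $\omega'$ by redrawing all active weights independently from $\pi_M$ and keeping the others. At each site the pair $(\omega,\omega')$ is exchangeable and $|\omega-\omega'|\le2M$.

Let $\omega^{[t]}$ be $\omega$ with slice $t$ taken from $\omega'$. Let $\rho^{[t]}_{n,k}$ be the corresponding marginal.

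**Proposition 10.** *For every $\delta>0$ there is $T=T(M,\delta)$ with the following property. Whenever $T\le k\le n$, there is a deterministic $t\in(k-T,k)$ such that*
$$\mathbb E\big\|\rho_{n,k}-\rho^{[t]}_{n,k}\big\|_1\le\delta .$$

*Proof.* We will choose $a\in(0,\frac12]$, then an integer $N$, then $\eta>0$. Write $\mu=\mu_n$ and $r_t=\exp(\omega'(t,S_t)-\omega(t,S_t))$.

**Step 1: nearly independent times.** For $i<t<j$ in $[k-T,k]$, put
$$c(i,t,j)=\mathbb E\,\mu\big[\mu(r_t\mid S_i,S_j)^2\big]\in[0,e^{4M}].$$
Colour each triple by $\lfloor c/\eta^2\rfloor$. By Ramsey's theorem, if $T=T(M,N,\eta)$ is large, there are times $t_0<\dots<t_{N+1}$ in $[k-T,k]$ all of whose triples have the same colour. Set
$$L=(S_{t_0},S_{t_{N+1}}),\qquad\Delta_i=\mu(r_{t_i}\mid S_{t_{i-1}},S_{t_{i+1}})-\mu(r_{t_i}\mid L),\quad1\le i\le N .$$
Under $\mu$ the path is a Markov chain. So conditioning $r_t$ on $(S_i,S_j)$ is the same as conditioning it on the whole path outside $(i,j)$. The two conditional expectations in $\Delta_i$ thus correspond to nested $\sigma$-fields, and
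$$\mathbb E\mu(\Delta_i^2)=c(t_{i-1},t_i,t_{i+1})-c(t_0,t_i,t_{N+1})\le\eta^2.\tag{7}$$

**Step 2: linearization.** For $\sigma\in\{\pm1\}^N$, let $\omega^\sigma$ use $\omega'$ on the slices $t_i$ with $\sigma_i=-1$, and $\omega$ elsewhere. Let $m_\sigma$ be the law of $L$ in this environment. For $l$ with $\mu(L=l)>0$, put
$$\Phi_\sigma=\prod_{i:\sigma_i=-1}r_{t_i},\qquad f_l(\sigma)=\log\mu(\Phi_\sigma\mid L=l).$$
Then $m_\sigma(l)\propto\mu(L=l)e^{f_l(\sigma)}$ and $m_\sigma(l)\le e^{4MN}\mu(L=l)$.

Let $\sigma^{i\pm}$ be $\sigma$ with its $i$-th coordinate set to $\pm1$. Define
$$\partial_if_l(\sigma)=f_l(\sigma^{i+})-f_l(\sigma^{i-}),\qquad v_{l,i}=-\log\mu(r_{t_i}\mid L=l).$$
Both numbers lie in $[-2M,2M]$. The variables $\Phi_{\sigma^{i+}}$ and $L$ depend only on the path outside $(t_{i-1},t_{i+1})$. Therefore
$$e^{-\partial_if_l(\sigma)}-e^{-v_{l,i}}=\frac{\mu(\Phi_{\sigma^{i+}}\Delta_i\mid L=l)}{\mu(\Phi_{\sigma^{i+}}\mid L=l)} .$$
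With (7), this gives, for every $\sigma$ and $i$,
$$\mathbb E\sum_lm_\sigma(l)\,|\partial_if_l(\sigma)-v_{l,i}|\le e^{10MN}\eta.\tag{8}$$

**Step 3: summing the influences.** Pinsker's inequality, applied in both directions, gives
$$\|m_{\sigma^{i+}}-m_{\sigma^{i-}}\|_1^2\le\sum_l\big(m_{\sigma^{i+}}(l)-m_{\sigma^{i-}}(l)\big)\,\partial_if_l(\sigma).$$
Here the normalizing constants cancel, because both measures have mass one. Write $\mathrm{Av}$ for the uniform average over $\sigma$. The average of the right side is $2\,\mathrm{Av}\sum_lm_\sigma(l)\sigma_i\partial_if_l(\sigma)$. By (8),
$$\frac1N\sum_{i=1}^N\mathbb E\,\mathrm{Av}\|m_{\sigma^{i+}}-m_{\sigma^{i-}}\|_1^2\le\frac2N\,\mathbb E\,\mathrm{Av}\sum_lm_\sigma(l)\langle\sigma,v_l\rangle+2e^{10MN}\eta.\tag{9}$$

**Step 4: few values of $L$ matter.** Let $\mathcal G$ be the event that $\sum_x\rho_{n,t_j}(x)^a\le N$ for $j=0$ and $j=N+1$. By Proposition 8, $\mathbb P(\mathcal G^c)\to0$ as $N\to\infty$, uniformly in $n$ and the times.

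Let $\mathcal L$ be the set of values $l=(x,y)$ for which both $\rho_{n,t_0}(x)$ and $\rho_{n,t_{N+1}}(y)$ are at least $e^{-10MN}$. On $\mathcal G$,
$$|\mathcal L|\le N^2e^{20aMN},\qquad m_\sigma(\mathcal L^c)\le e^{4MN}\cdot2Ne^{-10(1-a)MN}\le2Ne^{-MN}.$$
Neither $\mathcal L$ nor the vectors $v_l$ depend on $\sigma$. The usual bound on a maximum of Rademacher sums gives
$$\mathrm{Av}\max_{l\in\mathcal L}\langle\sigma,v_l\rangle^+\le2M\sqrt{2N\log(1+|\mathcal L|)} .$$
Off $\mathcal G$ or off $\mathcal L$, use $\langle\sigma,v_l\rangle\le2MN$. The right side of (9) is then at most
$$4M\sqrt{40aM}+o(1)+2e^{10MN}\eta,$$
where $o(1)\to0$ as $N\to\infty$, uniformly in $n,k,\eta$. Choose $a$, $N$, $\eta$ in this order so that this is at most $\delta^2$.

For each $\sigma$, the pair $(\omega^{\sigma^{i+}},\omega^{\sigma^{i-}})$ has the law of $(\omega,\omega^{[t_i]})$. So for some $i$, the laws of $L$ in $\omega$ and in $\omega^{[t_i]}$ have mean $\ell^1$ distance at most $\delta$. The transition kernel of the polymer from time $t_{N+1}$ to time $k$ does not involve slice $t_i$. Hence the same bound holds for the laws of $S_k$. ∎

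### Proof of Theorem 1

The last assertion of the theorem is Proposition 8. For the first, fix $\varepsilon>0$. Any probability vector $\rho$ and set $F$ satisfy
$$\rho(F)\le\big(\max_F\rho\big)^{1/2}\sum_x\rho(x)^{1/2}.\tag{10}$$
So Lemma 9 and Proposition 8 give $M$ and $\beta>0$ such that, for all $1\le t\le n$,
$$\mathbb P\big(\rho_{n,t}(x)\ge\beta\text{ for some active }(t,x)\big)\ge1-\varepsilon.\tag{11}$$
Let $\delta>0$, take $T$ from Proposition 10, and suppose $k\ge T$. Let $t$ be the time it provides.

Let $\mathcal H$ be generated by the slices other than $t$, the set of active sites in slice $t$, and the inactive weights in slice $t$. Given $\mathcal H$, the active weights of slice $t$ in $\omega$ and in $\omega^{[t]}$ are all independent with law $\pi_M$.

Let $\nu$ be as in Lemma 9. Let $X$ maximize $\nu$ among the active sites of slice $t$, with ties broken by a fixed enumeration. Then $X$ is $\mathcal H$-measurable. On the event in (11), $\rho_{n,t}(X)\ge e^{-2M}\beta$.

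Define $\tilde\omega$ by redrawing only the weight $\omega(t,X)$, independently from $\pi_M$. The pair $(\tilde\omega,\omega^{[t]})$ has the law of $(\omega,\omega^{[t]})$. By the triangle inequality,
$$\mathbb E\|\rho_{n,k}-\tilde\rho_{n,k}\|_1\le2\delta .$$

Let $F=\{y:|y-X|>T\}$ and $\zeta=\tilde\omega(t,X)-\omega(t,X)$. A path with $S_k\in F$ cannot visit $(t,X)$. So only the normalization changes its probability:
$$\tilde\rho_{n,k}(F)=\frac{\rho_{n,k}(F)}{1+\rho_{n,t}(X)(e^\zeta-1)} .$$
The denominator is at most $e^{2M}$. Since $\pi_M$ is nondegenerate, $\mathbb E[\,|e^\zeta-1|\mid\omega]\ge c_M>0$. Consequently
$$2\delta\ge c_Me^{-2M}\,\mathbb E\big[\rho_{n,k}(F)\rho_{n,t}(X)\big].$$
By (11), $\mathbb E\rho_{n,k}(F)\le\varepsilon+2\delta e^{4M}/(c_M\beta)$. Choose $\delta$ so that this is at most $2\varepsilon$. Then
$$\mathbb E\,\mu_n^{\otimes2}\big(|S_k-S'_k|>2T\big)\le4\varepsilon.\tag{12}$$
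For $k<T$ the left side is zero, so (12) holds for all $k\le n$.

It remains to centre at the mode. We have
$$\rho_{n,k}(x_{n,k})\,\mu_n(|S_k-x_{n,k}|>K)\le\mu_n^{\otimes2}(|S_k-S'_k|>K),$$
and $1/\rho_{n,k}(x_{n,k})$ is tight by (10) and Proposition 8. Together with (12), this proves the theorem. ∎

### Proof of Corollary 2

The overlap at time $k$ is at least $\rho_{n,k}(x_{n,k})^2$, whose reciprocal is tight. This gives the first claim.

By (12), there is a nondecreasing unbounded function $\phi\ge0$ with $\sup_{k\le n}\mathbb E\mu_n^{\otimes2}[\phi(|S_k-S'_k|)]\le C$. Let $\pi^n$ minimize $\mu_n[\sum_{k=1}^n\phi(|S_k-\pi_k|)]$ over nearest-neighbour paths $\pi$ from $0$. The minimum is at most the average over $\pi\sim\mu_n$, so its mean is at most $Cn$. Markov's inequality gives the second claim. ∎

## 6. The log-gamma polymer without boundary conditions

As in [DZ1], we use a Gibbs property to identify the local limit. Theorem 1 controls the mass far from the mode.

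Use up-right coordinates. Let $1/w_{ij}$, $i,j\ge1$, be i.i.d. Gamma$(2\theta)$. Let $Z_{ij}$ be the sum, over up-right paths from $(1,1)$ to $(i,j)$, of the product of the weights on the path. For $n\ge3$, put
$$a_i=\log Z_{i,n+1-i}\quad(1\le i\le n),\qquad b_i=\log Z_{i,n-i}\quad(1\le i<n).$$
The endpoint law after $n-1$ steps is proportional to $e^{a_i}$. Let $I$ be its a.s. unique mode, and put $D_k=a_I-a_{I+k}$.

The step $\log(G/G')$ has the even, log-concave density $q(x)\propto\cosh(x/2)^{-2\theta}$. For the walk $X$ with this step, started at $0$, let
$$V(x)=1+\sum_{j\ge1}P\big(-x<X_j<\min_{i<j}X_i\big),\qquad x\ge0,$$
be the renewal function of the descending ladder heights. By definition, $(R_1,\dots,R_K)$ has the probability density $V(x_K)\prod_{j=1}^Kq(x_j-x_{j-1})$ on $(0,\infty)^K$, where $x_0=0$.

### Known inputs

**(F1) Geometric RSK** [OSZ, NZ; see BZ, §3]. On the triangle $i,j\ge1$, $i+j\le n+1$, there is a bijection $w\mapsto t$ of positive arrays that preserves Lebesgue measure in logarithmic coordinates. It satisfies $t_{ij}=Z_{ij}$ on the border $i+j\in\{n,n+1\}$, and
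$$\sum\frac1{w_{ij}}=\frac1{t_{11}}+\sum\frac{t_{i-1,j}+t_{i,j-1}}{t_{ij}},\qquad\prod w_{ij}=\prod t_{ij}^{(-1)^{n+1-i-j}} .$$
Entries outside the triangle are read as $0$.

**(F2)** [GRSY, Theorem 4.1, with the lattice reflected]. If $i,j\to\infty$ with $i/j\to1$, then $Z_{i,j-1}/Z_{ij}$ converges in law to Gamma$(\theta)$.

**(F3)** [S, Theorem 2.4]. Let $\psi$ be the digamma function. For $0<u<1$, almost surely,
$$n^{-1}\log Z_{\lfloor nu\rfloor,\lfloor n(1-u)\rfloor}\to f(u)=\min_{0<\vartheta<2\theta}\big[-u\psi(\vartheta)-(1-u)\psi(2\theta-\vartheta)\big].$$

**(F4)** [CC, Theorem 5.1]. Let $q_L^+(x,y)$ be the $L$-step transition density of the walk, with all intermediate positions restricted to be positive. For fixed $x\ge0$, $\ q_L^+(x,0)\sim cV(x)L^{-3/2}$, with $c>0$ independent of $x$.

**(F5) The continuous FKG inequality** [KR]. Under a log-supermodular probability density on a product of intervals, bounded increasing functions are positively correlated.

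### Proof of Theorem 3

**Step 1: macroscopic estimates.** The bracket in (F3) is strictly convex in $\vartheta$, and its minimizer equals $\theta$ only for $u=\frac12$. Thus $f$ is differentiable, with unique maximum $f(\frac12)=-\psi(\theta)$. By Lemmas 4 and 5, $f$ extends to a continuous concave function on $[0,1]$, and $\max_i|a_i/n-f(i/n)|\to0$ in probability.

In particular $p=-\psi(\theta)-\log2$. If $\theta\le\frac12$, then $\mathbb Ee^\omega=\infty$. Otherwise $\mathbb Ee^\omega=1/(2\theta-1)$, and (2) is the classical inequality $\psi(\theta)>\log(\theta-\frac12)$. So Theorem 1 applies.

It also follows that $I/n\to\frac12$, and that $D_{\pm\lfloor\varepsilon n\rfloor}/n\to f(\frac12)-f(\frac12\pm\varepsilon)=o(\varepsilon)$, in probability. A diagonal argument gives integers $L_n\to\infty$ with $L_n=o(n)$ and
$$D_{\pm L_n}/L_n\to0\quad\text{in probability.}\tag{13}$$

**Step 2: the Gibbs property.** Let $\mathcal I=\sigma(t_{ij}:i+j<n)$ and $c_i=t_{i-1,n-i}+t_{i,n-i-1}$. By (F1), the density of $(a,b)$ given $\mathcal I$ is proportional to
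$$\exp\Big\{-2\theta\sum_{i\le n}a_i+\sum_{i<n}\big(2\theta b_i-e^{b_i-a_i}-e^{b_i-a_{i+1}}-c_ie^{-b_i}\big)\Big\}.\tag{14}$$
Put $s_i=c_i(e^{-a_i}+e^{-a_{i+1}})$ and $\varphi(x)=Ee^{-x/\Gamma}$, where $\Gamma\sim\mathrm{Gamma}(2\theta)$. The function $\varphi$ decreases from $\varphi(0+)=1$. Integrating out $b$, the density of $a$ given $\mathcal I$ is proportional to
$$e^{-\theta(a_1+a_n)}\prod_{i<n}q(a_{i+1}-a_i)\,\varphi(s_i).$$

Let $\mathsf B_{L,y}$ be the law of the $L$-step bridge of the walk from $0$ to $y\ge0$, conditioned to be positive in between. On $\{L<I\le n-L\}$, condition on $\mathcal I$, $I$, $a_I$, $D_L$ and $D_{-L}$. Then $(D_k)_{|k|\le L}$ has law
$$\mathsf B_{L,D_L}\otimes\mathsf B_{L,D_{-L}}\quad\text{reweighted by}\quad\Psi=\prod_{k=-L}^{L-1}\varphi\big(c_{I+k}e^{-a_I}(e^{D_k}+e^{D_{k+1}})\big).\tag{15}$$
The weight $\Psi$ is at most $1$ and is decreasing in each $D_k$.

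Since $q$ is log-concave, these bridge densities are log-supermodular, so (F5) applies. For $y'>y$, the ratio $q(y'-x)/q(y-x)$ increases in $x$. Hence (F5) also shows that $\mathsf B_{L,y}$ is stochastically increasing in $y$.

**Step 3: the interaction vanishes near the mode.** Put $F_i=c_ie^{-b_i}$ and $p_i=\mathbb Ee^{b_i-a_i}$. The recursion for $Z$ gives $e^{b_{i-1}-a_i}+e^{b_i-a_i}=1/w_{i,n+1-i}$, which has mean $2\theta$. The derivative of (14) in $b_i$ integrates to zero. Therefore, for $1\le i\le n-2$,
$$\mathbb EF_i=\mathbb Ee^{b_i-a_i}+\mathbb Ee^{b_i-a_{i+1}}-2\theta=p_i-p_{i+1}.$$
By (F2) and the bound $e^{b_i-a_i}\le1/w_{i,n+1-i}$, we have $p_i\to\theta$ whenever $i/n\to\frac12$. So $\sum_{i\in J_n}\mathbb EF_i\to0$ for any deterministic intervals $J_n$ with both endpoints $n/2+o(n)$.

Given $\mathcal I$ and $a$, the variable $F_i$ has density proportional to $x^{-2\theta-1}e^{-x-s_i/x}$. This law is stochastically increasing in $s_i$. Thus $\mathbb P(s_i>\delta)\le C_\delta\mathbb EF_i$ for each $\delta>0$, and $\max_{J_n}s_i\to0$ in probability. Since $c_ie^{-a_I}\le s_i$ and $I/n\to\frac12$, for every fixed $L$,
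$$\max_{|k|\le L}c_{I+k}e^{-a_I}\to0\quad\text{in probability.}\tag{16}$$

**Step 4: upper bound.** Let $h$ be a continuous increasing function of the coordinates $0<|k|\le K$, with values in $[0,1]$. Use (15) with $L=L_n$. By (F5), removing $\Psi$ can only increase the mean of $h$.

For $0<\eta<\theta$, consider the walk with step density $q_\eta(x)\propto e^{\eta x}q(x)$. It has positive drift. Let $\mathsf P_\eta$ be its law conditioned on the positive-probability event of staying positive forever. Under $\mathsf P_\eta$, given $X_L=y$, the first $L$ steps have law $\mathsf B_{L,y}$. Also $X_L/L$ tends to a positive constant. So (13) and monotonicity in $y$ give
$$\limsup_n\mathbb Eh(D)\le\mathsf P_\eta^{\otimes2}(h).$$

Decompose the tilted walk at its overall minimum. This shows that the first $K$ positions under $\mathsf P_\eta$ have density $V_\eta(x_K)\prod q_\eta(x_j-x_{j-1})$ on $(0,\infty)^K$, where $V_\eta$ is defined like $V$ for the tilted walk. Fatou's lemma gives $\liminf_{\eta\downarrow0}V_\eta\ge V$. The limiting density has mass one, so, as in [BD], these densities converge in $L^1$. Hence
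$$\limsup_n\mathbb Eh(D)\le Eh(R).$$
In particular, each $D_k$ is tight as $n\to\infty$.

**Step 5: lower bound.** Now use (15) with a fixed $L>K$. The endpoints $D_{\pm L}$ are tight, and $\mathsf B_{L,y}$ is increasing in $y$. Together with (16), this shows that the mean of $\Psi$ under the two bridges tends to $1$ in probability. Since $\Psi\le1$, the reweighting is negligible. Monotonicity in $y$ gives
$$\liminf_n\mathbb Eh(D)\ge\mathsf B_{L,0}^{\otimes2}(h).$$
Under $\mathsf B_{L,0}$, the first $K$ positions have density
$$\frac{q^+_{L-K}(x_K,0)}{q^+_L(0,0)}\prod_{j=1}^Kq(x_j-x_{j-1}).$$
By (F4) and Scheffé's lemma, $\mathsf B_{L,0}^{\otimes2}(h)\to Eh(R)$ as $L\to\infty$.

**Step 6: conclusion.** Steps 4 and 5 give $\mathbb Eh(D)\to Eh(R)$. Bounded continuous increasing functions determine a law, so $D\to R$ in finite-dimensional distributions.

By Theorem 1, the centred endpoint laws are tight in $\ell^1(\mathbb Z)$. Any limit point is a random probability vector $\xi'$ with its maximum at $0$, and $(\xi'_k/\xi'_0)_k$ has the law of $(e^{-R_k})_k$. Therefore $\xi'$ has the law of $\xi$. ∎
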